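\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\sd}{\mathbin{\triangle}}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[No Rips theorem in finite rank]{Median spaces of finite rank have no Rips theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an infinite finitely presented group that acts freely and properly on a median space of rank at most four, and fixes a point whenever it acts on a CAT(0) cube complex.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\begin{defn}
A metric space is \emph{median} if any three points have a unique \emph{median}, that is, a point lying metrically between each two of them. The \emph{rank} of a median space is the supremum of those $k$ for which it has a median subalgebra isomorphic to $\{0,1\}^k$. A group has \emph{property FW} if each of its actions on a CAT(0) cube complex, of finite or infinite dimension, fixes a point.
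\end{defn}

The geodesic median spaces of rank one are the $\mathbb R$-trees, and a CAT(0) cube complex of dimension $n$ with its $\ell^1$ metric is a median space of rank $n$. In rank one, a real action can often be traded for a simplicial one. Rips' theorem does this for free actions \cite{GLP}. Bestvina and Feighn \cite{BF} showed that a finitely presented group with a nontrivial stable action on an $\mathbb R$-tree acts nontrivially on a simplicial tree. Some hypothesis is needed, since Minasyan \cite{Min} found finitely generated groups with property FA that act on $\mathbb R$-trees without a fixed point.

Chatterji, Dru\c tu and Haglund \cite[Question 1.11]{CDH} asked about the corresponding passage from median spaces to cube complexes. In infinite rank it fails. Chatterji and Dru\c tu \cite{CD} proved that irreducible uniform lattices in products of groups $SO(n,1)$ act geometrically on median spaces, while these lattices have no nontrivial action on a finite-dimensional CAT(0) cube complex \cite{CFI}. However, they have no nontrivial action on a complete connected median space of finite rank either, by a theorem of Fioravanti \cite{FioSuper}. Fioravanti \cite{FioRoller} left open whether an unbounded, or proper, action on a median space of finite rank gives an action of the same kind on a cube complex. Chatterji and Dru\c tu \cite[\S1.d]{CD} ask whether there is a Rips-type theorem for stable, for example proper, actions of \emph{finitely presented} groups on median spaces of \emph{finite rank}. A theorem of this kind holds for a class of co-special actions, by work of Casals-Ruiz and Kazachkov \cite{CRK}.

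We answer these questions in the negative (cf.\ Theorems~\ref{thm:median} and~\ref{thm:FW}).

\begin{thm}\label{thm:main}
There is an infinite finitely presented group $G$ with the following properties.
\begin{enumerate}
\item $G$ acts freely on a complete geodesic median space of rank at most $4$, and the orbit maps are quasi-isometric embeddings. In particular, the action is proper.
\item $G$ has property FW.
\end{enumerate}
\end{thm}

Thus a free and proper action of a finitely presented group in finite rank need not yield any nontrivial cubical action, whatever stabilizers or dimension one allows. Our action is not cocompact, and we make no claim about cocompact actions or about the least possible rank.

The method starts from the proof by Bumagin and Kharlampovich \cite{BK} that $\mathbb Z^n$-free groups are CAT(0). They record the lengths that must agree in a gluing as a finite homogeneous linear system, transfer a solution from $\mathbb Z^n$ to $\mathbb Z$, and then glue nonpositively curved spaces along convex subspaces. We use this correspondence between gluings and length equations in the opposite direction. We glue a space from a real solution, in such a way that \emph{every} cubical action of its fundamental group gives an integer solution, realized by finite sets of halfspaces. Our Key Lemma says that these finite sets have to be empty.

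The Key Lemma rests on a phenomenon found by Bieri, Neumann and Strebel \cite{BNS}: for some finitely presented groups of piecewise linear homeomorphisms, the complement of their invariant has isolated irrational points. The $\mathbb R$-tree that we use is of the kind attached to such a point by Brown \cite{Brown}. We also use the Rips construction \cite{Rips,HW} and the simple groups of Burger and Mozes \cite{BM}. The way we add relators is in the spirit of cubical small cancellation theory \cite{Wise}, although no result of that theory is needed.

\medskip

Section~\ref{sec:prelim} collects facts on median spaces and commensurated subsets. In Section~\ref{sec:structure} we describe the tree and prove the Key Lemma. The group $G$ is constructed, and Theorem~\ref{thm:main} is proved, in Section~\ref{sec:gluing}.

\section{Median spaces and actions}\label{sec:prelim}

\subsection{Locally median spaces}
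Products and cube complexes always carry the $\ell^1$ metric. A subset of a median space is \emph{convex} if it contains every point lying between two of its points. We refer to \cite{CDH,Bow16} for the basic theory. A metric space is \emph{uniformly locally median} if, for some $\varepsilon>0$, every triple of diameter at most $\varepsilon$ has exactly one median.

\begin{thm}[Bowditch \cite{Bow21}]\label{thm:CH}
A complete, simply connected, uniformly locally median path-metric space is median.
\end{thm}

All our local models come from the next lemma.

\begin{lem}\label{lem:model}
Let $B$ be a geodesic median space and $L$ a finite flag complex. For each vertex $\xi$ of $L$, let $R_\xi\subseteq B$ be convex and let $(S_\xi,o_\xi)$ be a pointed geodesic median space. For $s\in\prod S_\xi$ put $\supp s=\{\xi\mid s_\xi\ne o_\xi\}$. Let $M\subseteq B\times\prod S_\xi$ consist of those $(b,s)$ for which $\supp s$ is empty or spans a simplex, and $b\in R_\xi$ for all $\xi\in\supp s$. Then $M$, with the induced metric, is a geodesic median space.
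\end{lem}

\begin{proof}
Let $(b,s)$ be the median, in the product, of three points of $M$. If $\xi\in\supp s$, then $\xi$ lies in the supports of at least two of the three points. These two have their first coordinates in $R_\xi$, so $b\in R_\xi$. If $\xi,\eta\in\supp s$ are distinct, then one of the three points has both in its support, so $\xi$ and $\eta$ are adjacent. Since $L$ is flag, $(b,s)\in M$.

To join two points of $M$ by a geodesic, first move to $o_\xi$ the coordinates that lie only in the first support. Then move $b$ and the coordinates in the common support. Finally move the coordinates that lie only in the second support.
\end{proof}

If $L$ is a point, the lemma says that gluing $R\times S$ to $B$ along a convex subset $R=R\times\{o\}$ gives a median space. Note that $B$ is convex in the result. We need one more special case.

\begin{defn}\textbf{(Star)}
A \emph{star} is a space $M$ as in Lemma~\ref{lem:model} in which every $(S_\xi,o_\xi)$ is $([0,\delta],0)$ and all the $R_\xi$ contain a given point $o\in B$. We think of the vertices of $L$ as directions at the centre $(o,0)$. A convex set $B'\subseteq B$ containing $o$ and a full subcomplex $L'\subseteq L$ determine a \emph{substar}, which is convex in $M$.
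\end{defn}

A vertex of a nonpositively curved cube complex has a neighbourhood that is a star, with $B$ a point and $L$ the link. The following operations take stars to stars.
\begin{enumerate}
\item[(M1)] Taking a wedge at the centres. The new $B$ is a wedge, and the new $L$ is a disjoint union.
\item[(M2)] Gluing $M'\times M''$ along a substar $M'$ given by $(B',L')$, where $M''$ is a star over a point with flag complex $L''$. This joins $L''$ to $L'$, and $R_\xi=B'$ for $\xi\in L''$.
\item[(M3)] Adding to $L$ some edges $\xi\eta$ with $R_\xi\cap R_\eta=\{o\}$, none of which lies in a triangle of the enlarged $1$-skeleton. For each new edge, this glues in one square along the axes of $\xi$ and $\eta$.
\end{enumerate}

\begin{defn}\textbf{(Straight path)}
A unit speed path in a locally median space is \emph{straight} if its sufficiently short subpaths are isometries onto convex sets. Two straight paths with the same initial point have the \emph{same direction} if they share an initial segment.
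\end{defn}

\begin{lem}\label{lem:straight}
A straight path $\gamma$ in a median space is a geodesic.
\end{lem}

\begin{proof}
Suppose that $\gamma|_{[0,t]}$ is a geodesic and that $J=\gamma[t-\delta,t+\delta]$ is convex. Let $m$ be the median of $\gamma(0)$ and the ends of $J$. Then $d(\gamma(0),p)=d(\gamma(0),m)+d(m,p)$ for all $p\in J$. The left side increases along the first half of $J$, so $m=\gamma(t-\delta)$. Hence $\gamma|_{[0,t+\delta]}$ is a geodesic.
\end{proof}

\subsection{Commensurated subsets}
Let a group $G$ act on a set $\Omega$. A subset $A\subseteq\Omega$ is \emph{commensurated} if the symmetric difference $A\sd gA$ is finite for all $g\in G$. If $G$ acts on a CAT(0) cube complex with a vertex $o$, then the set $A$ of halfspaces containing $o$ is commensurated, and $|A\sd gA|=2d(o,go)$. An action on a CAT(0) cube complex with bounded orbits fixes a point \cite{Ger}; see also \cite{Cor}. So $G$ has property FW provided that every commensurated subset differs from an invariant one by a finite set.

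Fix a commensurated subset $A\subseteq \Omega$. We say that a group \emph{has no finite quotients} if it has no proper subgroup of finite index. Such a group acts trivially on every finite set and has no nontrivial homomorphism to $\mathbb Z$.

\begin{defn}\textbf{(Sides of a subgroup)}
For $C\le G$, let $C^+$ be the union of the infinite $C$-orbits $O\subseteq\Omega$ with $O\setminus A$ finite. Let $C^-$ be the union of the infinite $C$-orbits $O$ with $O\cap A$ finite.
\end{defn}

The next lemma is modelled on the division of hyperplanes into essential, half-essential and trivial ones in \cite{CS}.

\begin{lem}\label{lem:sides}
Let $C,C',D\le G$ be finitely generated subgroups with no finite quotients.
\begin{enumerate}
\item The sets $C^+\setminus A$ and $C^-\cap A$ are finite, and $gC^\pm=(gCg^{-1})^\pm$ for all $g\in G$.
\item If $D$ centralizes $C$ and $C'$, then $D$ fixes every point of $C^+\cap C'^-$.
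\item If $D$ centralizes $C$, then every $\omega\notin C^+\cup C^-$ is fixed by $C$ or by $D$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Only finitely many $C$-orbits meet one of the sets $A\sd cA$, where $c$ runs over a finite generating set of $C$. Every other orbit lies in $A$ or misses $A$. This gives the first assertion. The second holds because $C^\pm$ does not change when $A$ is changed by a finite set.

(2) By (1), the set $C^+\cap C'^-$ is finite and $D$-invariant.

(3) Suppose that $C$ does not fix $\omega$, and let $O=C\omega$. Then $O$ is infinite, so both $S=O\cap A$ and $S^c=O\setminus A$ are infinite. As in (1), there are only finitely many $C$-orbits with this property. The group $D$ permutes them, so it preserves $O$. It acts by automorphisms on the connected, locally finite Schreier graph of $O$, and an element of $D$ that fixes one vertex fixes all of them. The map $d\mapsto|dS\setminus S|-|S\setminus dS|$ is a homomorphism $D\to\mathbb Z$, so it vanishes.

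Finitely many edges join $S$ to $S^c$. Let $F$ be a finite connected subgraph containing them all, and suppose that $dF\cap F=\emptyset$ for some $d\in D$. Then $dF$ misses one of the sets $S,S^c$, and $F$ misses one of the sets $dS,dS^c$. No edge leaves the intersection of the two sets that are missed, so this intersection is empty. It cannot be $S\cap dS$ or $S^c\cap dS^c$, since $S\sd dS$ is finite. Hence one of $S$, $dS$ contains the other. They are distinct, because their boundaries lie in the disjoint graphs $F$ and $dF$. This contradicts the vanishing of the homomorphism.

Therefore $dF$ meets $F$ for all $d\in D$. It follows that $D$ acts on $O$ through a finite group, and so acts trivially.
\end{proof}

\section{Structure of a piecewise linear action}\label{sec:structure}

\subsection{The group and its tree}
Let $Q$ be the group of increasing piecewise linear homeomorphisms of $[0,1]$ with finitely many breakpoints, all in $\mathbb Z[1/6]$, and with slopes of the form $2^m3^n$.

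\begin{thm}[Stein \cite{Stein}]\label{thm:stein}
The group $Q$ is finitely presented.
\end{thm}

Any two compact intervals with endpoints in $\mathbb Z[1/6]$ are related by a piecewise linear homeomorphism with such slopes and breakpoints; see \cite{Stein}. Hence $Q$ is transitive on increasing $k$-tuples in $\mathbb Z[1/6]\cap(0,1)$, and the elements of $Q$ supported in any such subinterval of $[0,1]$ form a copy of $Q$. We fix the following data.
\begin{itemize}
\item The subgroup $K\cong Q$ of elements that are the identity on $[0,1/6]$.
\item Elements $u,v\in Q$ that are linear on $[0,1/6]$, with slopes $2$ and $3$. Their inverses are also linear on $[0,1/6]$.
\item A nontrivial commutator $w=[f,g]$, where $f,g\in Q$ are supported in a compact interval $J\subset(0,1)$. After a conjugation, we may assume that the largest interval $[0,c]$ fixed pointwise by $w$ is $[0,1/36]$.
\end{itemize}

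The proof of the next lemma is the familiar double commutator trick of Higman.

\begin{lem}\label{lem:PL}
Suppose that $H\le Q$ contains a finite index subgroup of $K$, and an element $p$ that is linear on $[0,1/6]$ with slope $s<1$. Then $w\in H$.
\end{lem}

\begin{proof}
Choose $q\in Q$, with compact support in $(0,1)$, that moves $J$ entirely to its right. The group $K_n=p^nKp^{-n}$ consists of all elements that are the identity on $[0,s^n/6]$. So it contains $f$, $g$ and $q$ when $n$ is large. The subgroup $H$ contains a normal subgroup $H_0$ of finite index in $K_n$, and $q^m\in H_0$ for some $m\ge1$. The element $q^mf^{-1}q^{-m}$ is supported outside $J$, so it commutes with $f$ and $g$. Therefore $w=[[f,q^m],g]\in H_0$.
\end{proof}

Consider all strictly increasing piecewise linear maps $\varphi\colon[0,1]\to[0,1]$ with $\varphi(0)=0$. For $0<r\le1$ put $\varphi_r(x)=\varphi(rx)$. We regard $\{\varphi_r\}$ as a ray issuing from $\varphi$, with $-\log r$ as arc length. Since $\varphi_r$ is linear for small $r$, any two of these rays meet. The equality $\varphi_r=\psi_s$ determines the ratio $r/s$, and it is preserved by limits and by scaling $(r,s)$ down. So two rays have a first common point and coincide from there on. Hence the maps $\varphi$ form an $\mathbb R$-tree, on which $Q$ acts isometrically by $q\cdot\varphi=q\circ\varphi$. Let $T$ be the completion of this tree.

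For $0<r\le 6$ let $t_r\in T$ be the linear map $x\mapsto rx/36$. Put $I(r,s)=[t_r,t_s]$ and $E=I(1,6)$. The arc $I(r,s)$ has length $\log(s/r)$, and
\begin{equation}\label{e:arcs}
uI(1,3)=I(2,6),\qquad vI(1,2)=I(3,6).
\end{equation}
The group $K$ fixes $E$ pointwise. The element $w$ fixes $t_1$, but $wt_r$ is not linear when $r>1$. So $E$ and $wE$ leave $t_1$ in different directions.

\subsection{Integer weights}
We use the following form of the Rips construction \cite{Rips}.

\begin{thm}[{\cite[\S10]{HW}}]\label{thm:rips}
Every finitely presented group is the quotient of the fundamental group of a compact nonpositively curved square complex by a finitely generated normal subgroup.
\end{thm}

Let $Q=\Gamma/N$ be such a presentation, with $\Gamma$ acting freely and cocompactly on a CAT(0) square complex $Y$. The diagonal action of $\Gamma$ on the median space $Y\times T$, which has rank $3$, is free and proper. Choose lifts $\tilde u,\tilde v,\tilde w\in\Gamma$ of $u,v,w$. The preimage $\widetilde K\le\Gamma$ of $K$ is finitely generated, because $N$ and $K$ are.

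Fix a vertex $x_0$ of $Y$. We identify an arc $I\subset T$ with the segment $\{x_0\}\times I$. Choose a $\Gamma$-invariant graph $\widetilde\Theta$ with finitely many orbits of edges, as follows. Its vertices are points of $Y\times T$. Each edge is a segment $\{x\}\times I$, with $x$ a vertex of $Y$, or a segment $e\times\{t\}$, with $e$ an edge of $Y$. Edges are straight, and they are allowed to overlap. We require that:
\begin{enumerate}
\item[(a)] $\widetilde\Theta$ is connected.
\item[(b)] $I(1,2)$, $I(1,3)$, $I(2,6)$, $I(3,6)$, $E$ and $wE$ are edges.
\item[(c)] Let $(\gamma,I)$ be one of the pairs $(\tilde u,I(1,3))$, $(\tilde v,I(1,2))$, $(\tilde w,E)$, or $(k,E)$ with $k$ in a fixed finite generating set of $\widetilde K$. Then there is an edge path from $\gamma x_0$ to $x_0$ in $Y$ such that, for each edge $e$ of this path, the four sides of the rectangle $e\times\gamma I$ are edges of $\widetilde\Theta$.
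\end{enumerate}
Each requirement is met by adding finitely many orbits of edges.

\begin{defn}\label{defn:family}\textbf{(Reduced family)}
Let a group act on a set $\Omega$ and on a graph whose edges are straight paths. A \emph{reduced family} assigns a subset $A_z\subseteq\Omega$ to each vertex $z$, equivariantly, so that:
\begin{enumerate}
\item[(R1)] The set $W(e)=A_z\sd A_{z'}$ is finite for each edge $e$ from $z$ to $z'$.
\item[(R2)] $W(e)\cap W(e')=\emptyset$ whenever $e$ and $e'$ leave a common vertex in different directions.
\end{enumerate}
\end{defn}

\begin{lem}\label{lem:equations}
A reduced family has the following properties.
\begin{enumerate}
\item If an edge $e$ is the concatenation of edges $e'$ and $e''$, then $W(e)=W(e')\sqcup W(e'')$.
\item If edges $e_1,e_2,e_3,e_4$ bound a rectangle, in this order, then $W(e_1)=W(e_3)$.
\end{enumerate}
\end{lem}

\begin{proof}
In (1) we have $W(e)=W(e')\sd W(e'')$, and the two terms are disjoint by (R2). In (2) we have $W(e_1)=W(e_2)\sd W(e_3)\sd W(e_4)$, and $W(e_1)$ misses $W(e_2)$ and $W(e_4)$. So $W(e_1)\subseteq W(e_3)$. The reverse inclusion follows by symmetry.
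\end{proof}

\begin{rem}
Thus the integers $|W(e)|$ satisfy the linear equations that subdivisions and rectangles impose on the lengths of the edges. The transfer argument of \cite{BK} shows that these equations have positive integer solutions. The next lemma shows that no reduced family realizes such a solution.
\end{rem}

\begin{lem}\label{lem:key}\textbf{(Key Lemma)}
For every action of $\Gamma$ on a set and every reduced family on $\widetilde\Theta$, we have $W(E)=\emptyset$.
\end{lem}

\begin{proof}
For each pair $(\gamma,I)$ in (c), equivariance and Lemma~\ref{lem:equations}(2) give
\[
\gamma W(I)=W(\{\gamma x_0\}\times\gamma I)=W(\gamma I).
\]
So $\widetilde K$ preserves the finite set $W(E)$, and $\tilde wW(E)=W(wE)$. By (R2),
\begin{equation}\label{e:disjoint}
W(E)\cap\tilde wW(E)=\emptyset .
\end{equation}
Put $U=W(I(1,2))$ and $V=W(I(1,3))$. Subdividing $E$ at $t_2$ and at $t_3$, and using \eqref{e:arcs}, we get
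\[
W(E)=U\sqcup\tilde uV=V\sqcup\tilde vU .
\]
Hence there is a permutation $\sigma$ of $W(E)$ that acts as $\tilde v$ on $U$ and as $\tilde u^{-1}$ on $\tilde uV$.

Suppose that $W(E)\ne\emptyset$, and take a cycle $\omega_0,\omega_1,\dots,\omega_\ell=\omega_0$ of $\sigma$. Write $\omega_i=\gamma_i\omega_{i-1}$ with $\gamma_i\in\{\tilde v,\tilde u^{-1}\}$, and let $s_i$ be the slope at $0$ of the image of $\gamma_i$ in $Q$. The product $s=s_1\cdots s_\ell$ equals $3^m2^{-n}$ with $m+n=\ell\ge1$, so $s\ne1$. Replacing $\sigma$ by $\sigma^{-1}$, and the $\gamma_i$ by their inverses, we may assume that $s<1$. Now start the cycle at an index where the partial product of the $s_i$ is largest. Then $s_1\cdots s_i\le1$ for all $i$.

The maps $u^{\pm1},v^{\pm1}$ are linear on $[0,1/6]$. By induction on $i$, the image of $\gamma_i\cdots\gamma_1$ in $Q$ is linear on $[0,1/6]$ and maps this interval into itself. So the image $p$ of $\gamma_\ell\cdots\gamma_1$ is linear on $[0,1/6]$, with slope $s<1$.

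Let $H\le Q$ be the image of the stabilizer of $\omega_0$ in $\Gamma$. It contains $p$. It also contains a finite index subgroup of $K$, since $\widetilde K$ permutes $W(E)$. By Lemma~\ref{lem:PL}, $w\in H$. Thus $\tilde w\nu$ fixes $\omega_0$ for some $\nu\in N\le\widetilde K$. Then $\omega_0\in\tilde w\nu W(E)=\tilde wW(E)$, contrary to \eqref{e:disjoint}.
\end{proof}

\section{Gluing median spaces}\label{sec:gluing}

We now enlarge $Z_0=\Gamma\backslash(Y\times T)$ to a space $Z$, in such a way that every subset commensurated by $\pi_1(Z)$ gives a reduced family. All glued spaces carry their path metrics. The last ingredient is the following.

\begin{thm}[Burger--Mozes \cite{BM}]\label{thm:BM}
There is an infinite simple group that acts freely and cocompactly on a product of two regular trees, preserving the factors.
\end{thm}

Let $\Sigma_0$ be the quotient square complex. Choose an embedded circle $\alpha\subset\Sigma_0$ made of edges from the first factor, and take a vertex of $\alpha$ as base point. All powers of $\alpha$ are straight. Let $\Sigma$ be the wedge of copies of $\Sigma_0$, numbered $0,1,\dots,\ell$, where $\ell$ is specified below. The group $\pi_1(\Sigma)$ is finitely generated and has no finite quotients. The same is true of all its homomorphic images.

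\subsection{Products}
The first part of the construction has three steps.

\emph{Step 1.} Glue twelve rectangles $E\times[0,1]$, called \emph{pages}, to $Z_0$ along the image of the edge $E=E\times\{0\}$. Let $b_0,\dots,b_{11}$ be their top sides $E\times\{1\}$. Let $\Theta$ be the finite graph $\Gamma\backslash\widetilde\Theta$, together with the three new sides of each page. Identify all the vertices of $\Theta$ to a single point $y$. Each oriented edge $e$ of $\Theta$ is now a straight path from $y$ to $y$. We write $e$ also for its class in the fundamental group.

\emph{Step 2.} Attach four copies $\Sigma_1,\dots,\Sigma_4$ of $\Sigma$ at $y$, by their base points. For each edge $e$ of $\Theta$, with one chosen orientation, and each $i,j\in\{1,2,3,4\}$, form the space
\[
R=\Sigma\cup[0,|e|]\cup\Sigma ,
\]
which is a segment with a copy of $\Sigma$ attached at each end. Map its three parts to $\Sigma_j$, $e$ and $\Sigma_i$. This map is locally an isometry onto a convex set. Glue in $R\times\Sigma$ along $R\times\{\text{base point}\}$. Denote the copies $\{0\}\times\Sigma$ and $\{|e|\}\times\Sigma$ by $\Sigma(e;j,i)$ and $\Sigma(e^{-1};i,j)$.

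Thus $\Sigma(e;j,i)$ is defined for every oriented edge $e$, and it is based at $y$. We call $\Sigma_j$ and the $\Sigma(e;j,i)$ the \emph{marked copies of colour $j$}. Let $C_j$ and $D(e;j,i)$ be the images of their fundamental groups. By construction,
\begin{equation}\label{e:commute}
D(e;j,i)\ \text{ centralizes }\ C_j\ \text{ and }\ eC_ie^{-1}.
\end{equation}

\begin{defn}\textbf{(Separated pair)}
Two marked copies form a \emph{separated pair} if they have different colours and are not of the form $\Sigma(e;j,i)$, $\Sigma(e';j',i')$ with $e$ and $e'$ leaving $y$ in the same direction.
\end{defn}

The number of separated pairs depends only on $\Theta$. We take $\ell$ to be $65$ times this number.

\emph{Step 3.} Identify all vertices of the marked copies with $y$. Let $g_1,\dots,g_m$ list the edges of the marked copies and the edges of $\Theta$ other than the $b_i$. Attach circles $c_0,c_1,\dots,c_m$ of length $1$ at $y$, and call the result $Z_1$.

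Since $\widetilde\Theta$ is connected, $\pi_1(Z_1,y)$ is generated by the loops $b_i$, $c_k$ and $g_k$. Each of them is a straight path. Every point of $Z_1$ has a median neighbourhood, by Lemma~\ref{lem:model}. By (M1) and (M2), a neighbourhood of $y$ is a star in which $B$ is a wedge of small convex neighbourhoods in $Z_0$. We record the part of its structure that we need. A \emph{base direction} of a marked copy is a direction along an edge at its base point.
\begin{enumerate}
\item[(L1)] The two directions of a circle $c_k$ are isolated in $L$.
\item[(L2)] The direction at an end of $b_i$ is adjacent only to the direction of the neighbouring side of its page, and to the base directions of the copies $\Sigma(e;\cdot,\cdot)$, where $e=b_i^{\pm1}$ starts at this end.
\item[(L3)] A base direction of $\Sigma_j$ is adjacent only to base directions of its own summand $\Sigma_0$ and of the copies $\Sigma(e;j,i)$.
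\item[(L4)] A base direction of $\Sigma(e;j,i)$ is adjacent only to base directions of its own summand, to base directions of $\Sigma_j$, and, if $e$ does not lie in $Z_0$, to the initial direction of $e$.
\end{enumerate}
For all these directions $R_\xi=\{y\}$, except in (L4) when $e$ lies in $Z_0$. In that case $R_\xi$ is an initial segment of $e$. Taking the star small enough, we obtain the following from (L3) and (L4).

\begin{lem}\label{lem:separated}
Let $\xi$ and $\eta$ be base directions of the two members of a separated pair. Then $\xi$ and $\eta$ are not adjacent, they have no common neighbour, and $R_\xi\cap R_\eta=\{y\}$.\qed
\end{lem}

\subsection{Pentagons}
Glue five rectangles $[0,a_s]\times[0,a_{s+1}]$, $s\in\mathbb Z/5$, cyclically around a common vertex. The result is a locally median \emph{pentagon}, with five right-angled corners and five straight sides of lengths $a_{s-1}+a_{s+1}$. The linear map $(a_s)\mapsto(a_{s-1}+a_{s+1})$ is invertible and preserves the line of constant vectors. So any five positive numbers whose ratios are close enough to $1$ are the side lengths of such a pentagon.

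We attach two families of pentagons to $Z_1$, isometrically on each side. In the formulas below, $n$ is a large integer, and the factor in square brackets is present only in the side $s=1$. For large $n$ the five sides have nearly equal lengths, so the required pentagons exist.

\emph{First family.} Put $z_0=b_{11}$, and $z_k=c_k$ for $1\le k\le m$. Define words
\[
r_{0,0}=c_0,\qquad r_{k,0}=c_0g_kc_0\ \ (1\le k\le m),\qquad r_{k,1}=c_0c_{k+1}c_0\ \ (0\le k<m).
\]
For each word $r_{k,\delta}$, attach a pentagon with consecutive sides
\[
b_{5\delta+s}\ b_0^{\,n}\ [\,r_{k,\delta}\,]\ b_0^{\,n}\ z_k,\qquad s=1,\dots,5 .
\]

\emph{Second family.} For a marked copy $P$, let $\alpha_P^{(\nu)}$ be the loop $\alpha$ in its summand number $\nu$. For each separated pair $\{P,P'\}$, and each of the thirteen words
\[
r\in\{c_0,\ c_0b_0c_0,\ c_0b_1c_0,\ \dots,\ c_0b_{11}c_0\},
\]
attach a pentagon with consecutive sides
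\[
\alpha_{P'}^{(\nu_s)}\ \bigl(\alpha_P^{(0)}\bigr)^n\ [\,r\,]\ \bigl(\alpha_P^{(0)}\bigr)^n\ \alpha_P^{(\mu_s)},\qquad s=1,\dots,5 .
\]
Here $\mu_s,\nu_s\ge1$. We choose these indices so that each summand of positive index, in each marked copy, is used at most once in the whole family. Our choice of $\ell$ makes this possible.

Let $Z$ be the resulting space, let $X$ be its universal cover, and let $G=\pi_1(Z,y)$. From now on $C_j$ and $D(e;j,i)$ denote subgroups of $G$.

\begin{lem}\label{lem:generate}
The group $G$ is finitely presented and is generated by $b_0,\dots,b_{11}$. It is also generated by the two subgroups coming from any separated pair.
\end{lem}

\begin{proof}
Up to homotopy, $Z$ is obtained from $Z_0$ by attaching finitely many cells, and $\pi_1(Z_0)=\Gamma$ is finitely presented. So $G$ is finitely presented.

The pentagon of $r_{k,\delta}$ expresses this word in terms of the $b_i$ and $z_k$. The case $k=0$ shows that $c_0$ and $c_1$ lie in $\langle b_0,\dots,b_{11}\rangle$. By induction on $k$, so do all the $c_k$ and $g_k$. This proves the second assertion.

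The pentagons of a separated pair show that the subgroup generated by its two groups contains $c_0$ and every $c_0b_ic_0$. Hence it contains every $b_i$.
\end{proof}

\begin{lem}\label{lem:local}
The space $Z$ is complete and uniformly locally median. All powers of $b_0$ are straight in $Z$.
\end{lem}

\begin{proof}
First glue small neighbourhoods of the corners of the pentagons to the star at $y$. Each corner adds an edge to $L$. In the first family, this edge joins the terminal direction of some $z_k$ to the initial direction of one of $b_1,\dots,b_{10}$. In the second family, it joins base directions of the two members of a separated pair. By the choice of indices, the new edges are distinct.

By (L1), (L2) and Lemma~\ref{lem:separated}, the ends $\xi,\eta$ of a new edge are not adjacent in $L$, have no common neighbour in $L$, and satisfy $R_\xi\cap R_\eta=\{y\}$. So a triangle containing a new edge would contain two of them. Two new edges share a vertex only if both come from the first family. Their other ends are then directions of two different loops $b_i$ with $1\le i\le10$, or of two different loops $z_k$, and these are not adjacent. So (M3) applies, and we again have a star.

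Next we check that the sides of the pentagons are still straight. The edges of $\Theta$, the edges of the marked copies, the circles and the loops $\alpha_P^{(\nu)}$ are straight in their interiors, and no corner was glued along one of their interior turns. Every other turn in a side involves one of the following directions.
\begin{itemize}
\item A direction of $c_0$. It is isolated in $L$, and its set $R_\xi$ is $\{y\}$.
\item A direction of $b_0$, the other one being a direction of some $b_i$ or $c_k$. They are not adjacent, by (L1) and (L2).
\item A direction of $\alpha_P^{(0)}$. The other one is the second direction of the same loop, a base direction of another summand of $P$, or a base direction of $P'$. They are not adjacent, by the choice of $\alpha$, by (L3) and (L4), and by Lemma~\ref{lem:separated}.
\end{itemize}
None of these three kinds of direction lies in a new edge. So in each case the turn is a substar that is just an arc, and it is convex.

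Near any point of $Z_1$, the rest of the pentagons consists of finitely many pieces $J\times[0,\delta]$, each glued along a convex arc $J$. By Lemma~\ref{lem:model}, the result is median, and convex sets remain convex. Thus every point of $Z$ has a median neighbourhood, and the powers of $b_0$ are straight.

The space $Z_0$ is complete and uniformly locally median, since $\Gamma$ acts freely and cocompactly on $Y$. The space $Z$ differs from $Z_0$ only along a compact set. Completeness follows, and a Lebesgue number argument gives uniformity.
\end{proof}

\subsection{The two properties}

\begin{thm}\label{thm:median}
The space $X$ is a complete geodesic median space of rank at most $4$. The group $G$ is infinite, it acts freely on $X$, and the orbit maps are quasi-isometric embeddings.
\end{thm}

\begin{proof}
By Lemma~\ref{lem:local} and Theorem~\ref{thm:CH}, $X$ is a complete median space. Being connected, it is geodesic \cite{Bow16}. The group $G$ acts freely, by deck transformations. By Lemmas~\ref{lem:straight} and~\ref{lem:local}, $b_0$ has infinite order.

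The convex hull of a subalgebra $\{0,1\}^k$ is a product of $k$ nondegenerate intervals, so it contains a box $[0,\delta]^k$. The space $X$ is a locally finite union of closed pieces, each locally isometric to $Y\times T$, to some $R\times\Sigma$, to a rectangle or to a segment. A smaller box lies in a single piece, so $k\le4$.

Choose a compact set $Y_0\subset Y$ with $\Gamma Y_0=Y$. Let $\Phi_0\subset X$ be the image of $Y_0\times T$ under a lift of the map $Y\times T\to Z$. Let $\Phi_1\subset X$ be a compact set that projects onto the union of all the pieces glued to $Z_0$. The translates of $\Phi=\Phi_0\cup\Phi_1$ form a locally finite cover of $X$. By compactness, there is $\varepsilon>0$ such that the $\varepsilon$-neighbourhood of $\Phi_1$ meets only finitely many of them.

Suppose that a path of length less than $\varepsilon$ joins $\Phi$ to $g\Phi$. If it meets a translate $h\Phi_1$, then $h^{-1}$ and $h^{-1}g$ lie in a fixed finite set. Otherwise it lifts to $Y\times T$, and $g$ is the image of an element $\gamma\in\Gamma$ with $d(Y_0,\gamma Y_0)<\varepsilon$. So there is a finite set $F\subset G$ that contains every $g$ with $d(\Phi,g\Phi)<\varepsilon$. Let $x\in\Phi$. Subdividing a geodesic from $x$ to $gx$ shows that $g$ is a product of at most $d(x,gx)/\varepsilon+1$ elements of $F$. This proves the last assertion.
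\end{proof}

\begin{prop}\label{prop:reduce}
Let $G$ act on a set $\Omega$ and commensurate $A\subseteq\Omega$. Then there is $A'\subseteq\Omega$ such that $A\sd A'$ is finite and
\[
(A'\sd eA')\cap(A'\sd e'A')=\emptyset
\]
for all oriented edges $e,e'$ of $\Theta$ that leave $y$ in different directions.
\end{prop}

\begin{proof}
Points fixed by $G$ lie in no set $A\sd gA$, so we may remove them from $\Omega$. By Lemma~\ref{lem:generate}, no point is then fixed by both groups of a separated pair.

We claim that each $\omega\in\Omega$ lies in $C_j^+\cup C_j^-$ for at least three of the four colours $j$. Suppose that this fails for two colours $j\ne j'$. Choose oriented edges $e,e'$ that leave $y$ in different directions. By \eqref{e:commute} and Lemma~\ref{lem:sides}(3), $\omega$ is fixed by $C_j$ or by $D(e;j,1)$. Likewise it is fixed by $C_{j'}$ or by $D(e';j',1)$. In each of the four cases the two groups come from a separated pair. This contradiction proves the claim.

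Let $A'$ be the set of points that lie in $C_j^+$ for at least two colours $j$. By the claim, a point outside $A'$ lies in $C_j^-$ for at least two colours. Hence
\[
A\sd A'\subseteq\bigcup_j\bigl((C_j^+\setminus A)\cup(C_j^-\cap A)\bigr),
\]
and this set is finite by Lemma~\ref{lem:sides}(1).

Now let $\omega\in A'\sd eA'$. If $\omega\in A'\setminus eA'$, then $\omega\in C_j^+$ for two colours $j$, and $\omega\in eC_i^-=(eC_ie^{-1})^-$ for some $i$. If $\omega\in eA'\setminus A'$, the same holds with the signs exchanged. In both cases \eqref{e:commute} and Lemma~\ref{lem:sides}(2) show that $D(e;j,i)$ fixes $\omega$ for two different colours $j$.

If also $\omega\in A'\sd e'A'$, then $\omega$ is fixed by some $D(e';j',i')$. One of our two colours $j$ differs from $j'$. When $e$ and $e'$ have different directions, $\Sigma(e;j,i)$ and $\Sigma(e';j',i')$ form a separated pair, which is impossible.
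\end{proof}

\begin{thm}\label{thm:FW}
The group $G$ has property FW.
\end{thm}

\begin{proof}
Let $G$ commensurate a subset $A$ of a $G$-set $\Omega$, and let $A'$ be given by Proposition~\ref{prop:reduce}. Consider the graph in $X$ formed by all lifts of the edges of $\Theta$. Its vertices are the points $g\tilde y$, where $\tilde y$ is a fixed lift of $y$. The lift of an oriented edge $e$ that starts at $g\tilde y$ ends at $ge\tilde y$. Put $A_{g\tilde y}=gA'$. By Proposition~\ref{prop:reduce}, this is a reduced family.

The map $Y\times T\to Z$ lifts to a map $Y\times T\to X$ that is equivariant with respect to a homomorphism $\Gamma\to G$. This map is locally injective, and it takes edges of $\widetilde\Theta$ to edges of our graph. So the family pulls back to a reduced family on $\widetilde\Theta$. By the Key Lemma, $W(E)=\emptyset$.

A lift of the $i$-th page is a rectangle that has $E$ and a lift of $b_i$ as opposite sides. By Lemma~\ref{lem:equations}(2), a translate of $A'\sd b_iA'$ equals $W(E)$. Thus $b_iA'=A'$ for $i=0,\dots,11$. These elements generate $G$ by Lemma~\ref{lem:generate}. So $A'$ is $G$-invariant, and it differs from $A$ by a finite set.
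\end{proof}

Theorem~\ref{thm:main} follows from Lemma~\ref{lem:generate} and Theorems~\ref{thm:median} and~\ref{thm:FW}.

\end{document}
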